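\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mJ}{\mathcal{J}}
\newcommand{\mU}{\mathcal{U}}
\newcommand{\mW}{\mathcal{W}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\bar}{\overline}
\renewcommand{\hat}{\widehat}
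\renewcommand{\pmod}[1]{\ (\textnormal{mod } #1)}

\title[The divisor function beyond the Selberg--Hooley range]{The divisor function beyond the Selberg--Hooley range via bilinear forms with Kloosterman sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for every modulus $q \le X^{2/3+\delta}$, the divisor function on $[1,X]$ is equidistributed in all but $O(q^{\eps})$ reduced residue classes, where $\delta=\delta(\eps)>0$. Likewise, all but $O(q^\eps)$ modular hyperbolas have the expected number of points in a given square of side $q^{3/4-\delta}$. For prime moduli, earlier bounds allow about $q^{1/4}$ exceptions. The proofs rest on the fact that no sequence of length $\sqrt q$ correlates with more than $q^\eps$ dilates of the Kloosterman sum, which we deduce from a maximal inequality.
\end{abstract}

\maketitle

\section{Introduction}

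\subsection{The main result}
Let $\tau$ be the divisor function, and for $(a,q)=1$ put
\[
 \Delta(X;q,a) := \sum_{\substack{n\le X\\ n\equiv a \pmod{q}}}\tau(n)-\frac1{\phi(q)}\sum_{\substack{n\le X\\ (n,q)=1}}\tau(n).
\]
Selberg and Hooley observed that Weil's bound for Kloosterman sums gives equidistribution for $q\le X^{2/3-\eps}$. More precisely, for $q \le X$ one has (see \cite{PV})
\begin{equation}\label{eq:SH}
 \Delta(X;q,a)\ll (X^{1/3}+q^{1/2})X^{o(1)}.
\end{equation}
The exponent $2/3$ has been exceeded for smooth moduli \cite{Irving}, for high prime powers \cite{Khan,LSZ}, and on average over moduli with suitable factors \cite{FI,GM}. These arguments need a factorization of $q$, and for primes the exponent has not moved since the 1950s.

It is therefore natural to ask how many classes can fail to be equidistributed once $q$ passes $X^{2/3}$. The mean square bound $\sum_a|\Delta(X;q,a)|^2\ll X^{1+o(1)}$ of Blomer \cite{Blomer} leaves room for about $q^{1/2}$ of them; see \cite{BHS,KS} for related averages. For prime $q$, the bilinear bound of Bag--Shparlinski \cite{BagS}, which builds on Kowalski--Michel--Sawin \cite{KMS2}, can be used to lower this to about $q^{1/4}$. We reduce the exponent to an arbitrarily small number, for all moduli.

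\begin{theorem}\label{thm:divisor}
For every $\eps\in(0,\frac14]$ there is $\delta>0$ with the following property. For each $q\in\Z_+$ there is a set $\mE_q\subset(\Z/q\Z)^\times$ with $|\mE_q|\ll_\eps q^\eps$ such that
\[
 \Delta(X;q,a)\ll_\eps \frac{X^{1-\delta}}{q}
\]
for all $a\in(\Z/q\Z)^\times\setminus\mE_q$ and all $X$ with $q\le X^{2/3+\delta}$. For prime $q$ one can take $\delta\gg\eps^2$.
\end{theorem}

\begin{remark}
One expects $\mE_q$ to be empty. We do not prove this, and the theorem says nothing about a class fixed in advance. The same method applies to Hecke eigenvalues; see Remark \ref{rem:cusp}.
\end{remark}

\subsection{Modular hyperbolas}
For $H\le q$ and $(a,q)=1$, Weil's bound shows that $xy\equiv a\pmod{q}$ has $\phi(q)H^2/q^2+O(q^{1/2+o(1)})$ solutions in a square of side $H$. Finding solutions when $H$ is a power smaller than $q^{3/4}$ is a well-known open problem \cite{Shp}. Theorem \ref{thm:divisor} will follow from the next result, which does this for all but $O(q^\eps)$ values of $a$.

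\begin{theorem}\label{thm:hyperbola}
For every $\eps\in(0,\frac14]$ there is $\delta>0$ with the following property. Let $q\in\Z_+$, and let $I_1,I_2\subset\R$ be intervals of lengths $H_1,H_2\ge q^{1/4}$ with $H_1H_2\ge q^{3/2-\delta}$. Then
\[
 \#\{(x,y)\in (I_1\times I_2)\cap\Z^2 : xy\equiv a\pmod{q}\}=\frac{\phi(q)}{q^2}H_1H_2\big(1+O_\eps(q^{-\delta})\big)
\]
for all but $O_\eps(q^\eps)$ classes $a\in(\Z/q\Z)^\times$. For prime $q$ one can take $\delta\gg\eps^2$.
\end{theorem}

In particular, the products $xy$ with $1 \le x,y\le q^{3/4-\delta/2}$ miss only $O(q^\eps)$ reduced classes.

\subsection{Bilinear forms with Kloosterman sums}
Both problems lead to sums $\sum_n\beta_nS(a,n;q)$ of length about $\sqrt q$. We treat $\beta$ as an arbitrary sequence and sum over the exceptional classes $a$, about which nothing is known. This calls for the following estimate, in which $\|\cdot\|$ is the $2$-norm.

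\begin{theorem}\label{thm:general}
For every $\eps\in(0,\frac14]$ there is $\delta>0$ with the following property. Let $c\in\Z_+$, let $\mM\subset(\Z/c\Z)^\times$ be any set of size $M\ge c^\eps$, and let $\mJ\subset\Z$ be an interval of length $N\ge c^{1/2-\delta}$. Then for all complex sequences $(\alpha_m)_{m\in\mM}$ and $(\beta_n)_{n\in\mJ}$,
\[
 \sum_{m\in\mM}\sum_{n\in\mJ}\alpha_m\beta_nS(m,n;c)\ll_\eps\|\alpha\|\|\beta\|\sqrt{MNc}\;c^{-\delta}.
\]
For prime $c$ one can take $\delta=\eps^2/11$.
\end{theorem}

For prime moduli we prove an explicit bound of Burgess type.

\begin{theorem}\label{thm:prime}
Let $p$ be prime, let $\mM\subset\F_p^\times$ be any set of size $M<p^{1/3}$, and let $\mJ\subset\Z$ be an interval of length $N$, with $M\le N\le p/M$. Then for every fixed integer $\ell\ge2$,
\[
 \sum_{m\in\mM}\sum_{n\in\mJ}\alpha_m\beta_nS(m,n;p)\ll\|\alpha\|\|\beta\|\sqrt{MN}\,p^{\frac12+o(1)}
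 \bigg(\frac1{\sqrt M}+\Big(\frac{\sqrt p}{N}\Big)^{\frac12-\frac1{4\ell}}\Big(\frac1M+\frac{p^{3/2}}{M^{\ell+1}}\Big)^{\frac1{4\ell}}\bigg).
\]
\end{theorem}

\begin{remark}
Weil's bound gives $\|\alpha\|\|\beta\|\sqrt{MN}c^{1/2+o(1)}$ for these forms. Completion improves on this when $M\ge c^\eps$ and $N\ge c^{1/2+\eps}$; see \cite[Theorem 1.17]{FKM} and \cite[Theorem 5.7]{BP}. When $N\le\sqrt p$, the bounds of \cite{KMS1,KMS2,BagS} for primes need at least $MN>p^{3/4}$, even if $\mM$ is an interval.

For general moduli, the results of Mili\'cevi\'c--Qin--Wu \cite{MQW}, Pascadi \cite{Pas} and Blomer--Pascadi \cite{BP} concern two variables whose lengths are both sizeable powers of $c$. For two intervals of length $\sqrt c$, the saving $c^{-1/32}$ of \cite{BP} is much larger than that of Theorem \ref{thm:general}. What matters for us is that $\mM$ may be both tiny and unstructured.

A very short variable has been handled before when $c$ factors well \cite{BM}, and for prime $c$ when $\beta_n=1$ \cite{BanksS,KSWX}. Neither case covers Theorem \ref{thm:divisor} for primes.
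\end{remark}

\subsection{Sketch of the argument for prime moduli}
Write $K(x)=p^{-1/2}S(x,1;p)$, and suppose that $N\approx\sqrt p$, $M=p^\eps$ and $|\alpha_m|\le1$. We apply Cauchy--Schwarz and Poisson summation in $n$. The complete sum that appears is usually bounded by $O(\sqrt p)$, as in \cite[Lemma 5.6]{BP}, and this recovers exactly the trivial estimate. A M\"obius substitution shows that it is itself a Kloosterman sum times a phase. We therefore need some cancellation in
\begin{equation}\label{eq:sketch}
 \sum_{h\le\sqrt p}\ \sum_{m'\in\mM}\Big|\sum_{m\in\mM}\alpha_m K(m m'\bar h^2)\,e\Big(-\frac{m\bar h}{p}\Big)\Big|.
\end{equation}

The inner sum depends on the two parameters $t=m'\bar h^2$ and $y=-\bar h$. For a sum depending on $j$ parameters in $\F_p$, high moments and the Riemann hypothesis over finite fields typically show that at most $p^{j/2}$ parameter values give a large sum. Only $M\sqrt p$ pairs $(t,y)$ occur in \eqref{eq:sketch}, far too few to use this with $j=2$.

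The main point is that $y$ can be discarded at no cost, because it enters through a character. We show that
\[
 \max_{y\in\F_p}\Big|\sum_{m\in\mM}\alpha_mK(mt)\,e\Big(\frac{my}{p}\Big)\Big|
\]
is large for at most about $\sqrt p$ values of $t$, whatever the additive structure of $\mM$. On the other hand, $t=m'\bar h^2$ takes about $M\sqrt p$ different values. So most terms of \eqref{eq:sketch} are small. We carry out this last step with H\"older's inequality in three factors, as in Burgess's method and in \cite{KMS1,BP}.

\subsection{A dilation argument for general moduli}
Two things go wrong for composite $c$. The set $\mM$ may be poorly distributed modulo divisors of $c$. Also, Kloosterman sums modulo $p^2$ are elementary, and their dilates are no longer independent.

We deal with both by creating a new variable. Before applying Poisson summation, we multiply $n$ by a small integer $v$, enlarge the range of $vn$ to a full interval by positivity, and average over $v$. This increases the diagonal term, where there is room to spare, and replaces $h$ by $vh$. We take $v$ to be a product of two primes. If $c$ has a sizeable square-free part, we apply the maximal inequality to one of these primes. Otherwise the sum over $v$ is a bilinear form with modular inverses, to which Karatsuba's method \cite{Kar} applies.

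\section{Notation and preliminaries}

\subsection{General notation}
Implied constants may depend on $\eps$ and on fixed integers such as $k$ and $\ell$. A factor $c^{o(1)}$ stands for a quantity that is $O_\eta(c^\eta)$ for every $\eta>0$. We often use that $\tau(c)$ and $O(1)^{\omega(c)}$ are of this form, where $\omega(c)$ is the number of prime divisors of $c$. The symbol $\E$ denotes an average over a finite set. A bar denotes the inverse of a residue class or the conjugate of a complex number. The length of an interval in $\Z$ is its cardinality.

We put $e_c(x)=e(x/c)=\exp(2\pi ix/c)$, $\hat f(\xi)=\int_\R f(x)e(-x\xi)\,dx$, and
\[
 S(m,n;c)=\sum_{x\in(\Z/c\Z)^\times}e_c(mx+n\bar x),\qquad K_c(x)=c^{-1/2}S(x,1;c).
\]
For nonnegative functions $\nu,F$ on a finite set and $\ell\ge2$, H\"older's inequality gives
\begin{equation}\label{eq:holder}
 \sum\nu F^2\le\Big(\sum\nu\Big)^{1-2/\ell}\Big(\sum\nu^2\Big)^{1/\ell}\Big(\sum F^{2\ell}\Big)^{1/\ell}.
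\end{equation}

\subsection{Kloosterman sums and congruences}
The function $K_c$ is real, and $|K_c(x)|\le\tau(c)$ by Weil's bound \cite[Corollary 11.12]{IK}. If $(m,c)=1$, then $S(m,n;c)=\sqrt c\,K_c(mn)$. For $(r,s)=1$ one has
\begin{equation}\label{eq:mult}
 K_{rs}(x)=K_r(\bar s^2x)K_s(\bar r^2x).
\end{equation}
We also need the Selberg--Kuznetsov identity \cite{Kuz}
\begin{equation}\label{eq:selberg}
 S(m,n;c)=\sum_{d\mid(m,n,c)}d\,S(mn/d^2,1;c/d).
\end{equation}

Call a tuple \emph{paired} if each value occurs in it an even number of times. The next lemma is a consequence of the work of Deligne and Katz.

\begin{lemma}[{\cite[Proposition 3.2]{FGKM}, \cite[Corollary 1.6]{FKM2}}]\label{lem:products}
Let $p$ be prime. If $(\lambda_1,\dots,\lambda_{2\ell})\in(\F_p^\times)^{2\ell}$ is not paired, then
\[
 \sum_{t\in\F_p^\times}K_p(\lambda_1t)\cdots K_p(\lambda_{2\ell}t)\ll_\ell\sqrt p.
\]
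\end{lemma}

For paired tuples we use the trivial bound $O_\ell(p)$. The following count is needed only for the explicit exponents in the prime case.

\begin{lemma}[{\cite[Theorem 2.1]{BanksS}}]\label{lem:BS}
Let $\mathcal R\subset\F_p^\times$ have at most $M<p^{1/3}$ elements, and let $1\le H\le p/2$. The number of solutions to $r_1h_1\equiv r_2h_2\pmod{p}$ with $r_i\in\mathcal R$ and $1\le h_i\le H$ is
\[
 \ll H^2M^2p^{-1}+HMp^{o(1)}+M^2.
\]
\end{lemma}

\section{Correlations of Kloosterman sums}

\subsection{Dilation and completion}
For $m,m'\in(\Z/c\Z)^\times$ and $h\in\Z$, define
\begin{equation}\label{eq:C-def}
\begin{aligned}
 C_c(m,m',h)&:=\frac1{\sqrt c}\sum_{n\pmod{c}}K_c(mn)K_c(m'n)e_c(hn)\\
 &\phantom{:}=\frac1{\sqrt c}\sum_{\substack{x\pmod{c}\\ (x(x+h),c)=1}}e_c\big(m\bar x-m'\bar{(x+h)}\big).
\end{aligned}
\end{equation}
The second expression comes from opening both Kloosterman sums. The first shows that $C_c$ is symmetric in $m$ and $m'$. By Cauchy--Schwarz, the bilinear forms in Theorems \ref{thm:general} and \ref{thm:prime} are at most $\|\beta\|\sqrt{c\,\Sigma(\mJ)}$ in absolute value, where
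\[
 \Sigma(\mJ):=\sum_{n\in\mJ}\Big|\sum_{m\in\mM}\alpha_mK_c(mn)\Big|^2.
\]
Fix a Schwartz function $\Phi\ge0$ such that $\Phi\ge1$ on $[0,1]$ and $\hat\Phi$ is supported in $[-\frac12,\frac12]$.

\begin{lemma}\label{lem:completion}
Suppose that $\mJ\subset(n_0,n_0+N]$ with $n_0\in\Z$. Let $v\in\Z_+$ be coprime to $c$, let $L\ge vN$, and put $H=c/(2L)$. Then
\[
 \Sigma(\mJ)\le O(L\|\alpha\|^2)+\frac L{\sqrt c}\sum_{0<|h|\le H}\hat\Phi\Big(\frac{hL}c\Big)e_c(-hvn_0)\sum_{m,m'\in\mM}\alpha_m\bar{\alpha_{m'}}\,C_c(\bar vm,\bar vm',h).
\]
\end{lemma}

\begin{proof}
The map $n\mapsto vn$ sends $\mJ$ injectively into $(vn_0,vn_0+L]$. Hence
\[
 \Sigma(\mJ)\le\sum_{n\in\Z}\Phi\Big(\frac{n-vn_0}L\Big)\Big|\sum_{m\in\mM}\alpha_mK_c(\bar vmn)\Big|^2.
\]
Expanding the square and applying Poisson summation modulo $c$ gives the stated sum, together with the term $h=0$. By \eqref{eq:C-def} and Parseval's identity, that term is
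\[
 \frac{L\hat\Phi(0)}c\sum_{x\in(\Z/c\Z)^\times}\Big|\sum_{m\in\mM}\alpha_me_c(mx)\Big|^2\ll L\|\alpha\|^2.\qedhere
\]
\end{proof}

\subsection{Evaluating the complete sums}
We begin with an elementary identity, which we do not claim as new. From the $\mathrm{SL}_2$ point of view of \cite{Pas,BP}, it reflects the Bruhat decomposition of a lower triangular unipotent matrix.

\begin{lemma}\label{lem:identity}
If $p$ is prime and $p\nmid mm'h$, then
\[
 C_p(m,m',h)=e_p\big(-(m+m')\bar h\big)K_p(mm'\bar h^2)-p^{-1/2}.
\]
\end{lemma}

\begin{proof}
In the second expression in \eqref{eq:C-def}, substitute $z=1+h\bar x$, which runs over $\F_p\setminus\{0,1\}$. Then $\bar x=\bar h(z-1)$ and $\bar{(x+h)}=\bar h(1-\bar z)$, so the phase is $\bar h(mz+m'\bar z-m-m')$. The missing value $z=1$ would contribute $1$ to the sum.
\end{proof}

For general $c$, we need to know how $C_c(vm,vm',h)$ depends on the unit $v$. If $r\mid c$ is square-free and coprime to $hc/r$, we put
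\begin{equation}\label{eq:tr}
 t_r:=mm'\,\bar{(hc/r)}^2\in(\Z/r\Z)^\times.
\end{equation}

\begin{proposition}\label{prop:structure}
Let $m,m'\in(\Z/c\Z)^\times$, $h\in\Z$ and $g=(h,c)$. As a function of $v\in(\Z/c\Z)^\times$, the sum $C_c(vm,vm',h)$ is a sum of at most $c^{o(1)}$ terms of the form
\begin{equation}\label{eq:term}
 \gamma\,\Big(\frac vd\Big)\,e(\theta v)\,K_r(t_rv^2).
\end{equation}
Here $d$ is an odd divisor of $c$, $r$ is a square-free divisor of $c$ coprime to $hc/r$, and $\theta$ is a rational number whose reduced denominator $s$ divides $c$. None of $\gamma,d,r,\theta$ depends on $v$, and
\begin{equation}\label{eq:gamma}
 \gamma\ll c^{o(1)}\min\Big(g^{1/2},\ g\Big(\frac{rs}c\Big)^{1/4}\Big).
\end{equation}
\end{proposition}

\begin{proof}
By the Chinese remainder theorem, $C_c(m,m',h)$ is the product over $p^j\,\|\,c$ of the sums $C_{p^j}(\xi_pm,\xi_pm',h)$, where $\xi_p=\bar{c/p^j}$. By \eqref{eq:mult}, a product of local terms \eqref{eq:term} is again of that form. So it suffices to treat $c=p^j$, with $O(1)$ terms and with an absolute constant in place of $c^{o(1)}$. If $j=1$ and $p\nmid h$, this is Lemma \ref{lem:identity}. In all other cases we will have $r=1$.

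Lift $m,m'$ to integers, and put $p^i=(m-m',h,p^j)\le g$ and $\kappa=j-i$. If $\kappa=0$, the sum is the constant $p^{-j/2}\phi(p^j)$, which satisfies \eqref{eq:gamma} since $g=p^j$. So let $\kappa\ge1$. Then
\[
 C_{p^j}(vm,vm',h)=p^{i-j/2}\,T(v),\qquad T(v):=\sum_{\substack{x\pmod{p^\kappa}\\ p\nmid x(x+h)}}e_{p^\kappa}(vf(x)),\qquad f(x):=\frac{Ax+B}{x(x+h)},
\]
where $A=(m-m')/p^i$ and $B=mh/p^i$ are not both divisible by $p$. We have
\[
 f'(x)=-\frac{P(x)}{x^2(x+h)^2},\qquad P(x):=x(Ax+B)+B(x+h),\qquad P'(x)=2(Ax+B).
\]
Moreover,
\begin{equation}\label{eq:unit}
 p\mid P(x)\ \text{ and }\ p\nmid x(x+h)\quad\Longrightarrow\quad p\nmid Ax+B,
\end{equation}
since otherwise $p$ would divide $B$ and then $A$. In particular, $f$ is a unit at its critical points.

\emph{Case 1: $p$ is odd and $\kappa\ge2$.} By \eqref{eq:unit}, the relevant roots of $P$ modulo $p$ are simple, so they lift to at most two roots $x_0\in\Z_p$. Stationary phase \cite[Lemmas 12.2 and 12.3]{IK} gives
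\[
 T(v)=p^{\kappa/2}\sum_{x_0}\epsilon(x_0)\Big(\frac vp\Big)^{\kappa}e_{p^\kappa}(vf(x_0)),\qquad|\epsilon(x_0)|=1.
\]
For odd $\kappa$, the Legendre symbol comes from the Gauss sum $\sum_ze_p(\bar2vf''(x_0)z^2)$. Each term thus has $|\gamma|=p^{i/2}$ and $s/c=p^{-i}$, and \eqref{eq:gamma} holds.

\emph{Case 2: $p$ is odd and $\kappa=1$.} Having excluded the case of Lemma \ref{lem:identity}, we have $p\mid h$. Hence $T(v)=\sum_{z\ne0}e_p(v(Az+Bz^2))$. This is $-1$ if $p\mid B$, and otherwise it is
\[
 -1+\epsilon\sqrt p\,\Big(\frac vp\Big)e_p(-vA^2\bar{4B}),\qquad|\epsilon|=1.
\]
So $|\gamma|\le p^{i/2}\le g^{1/2}$. As $c=p^{i+1}\le g^2$, this gives \eqref{eq:gamma}.

\emph{Case 3: $p=2$.} If $\kappa\le3$, we keep the $O(1)$ terms of $T(v)$ as they are. They have $|\gamma|\le2^{i/2}$, and $c\le 8\cdot 2^i$. If $\kappa\ge4$, put $n=\lfloor\kappa/2\rfloor$. Summing over each class modulo $2^{\kappa-n}$ gives
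\[
 T(v)=2^n\sum_{\substack{0\le x<2^{\kappa-n},\ 2\nmid x(x+h)\\ 2^n\mid P(x)}}e_{2^\kappa}(vf(x)).
\]
For two such points $x\equiv x'\pmod{4}$, the second factor in
\[
 P(x')-P(x)=(x'-x)\big(2(Ax+B)+A(x'-x)\big)
\]
is $2$ modulo $4$ by \eqref{eq:unit}, so $x\equiv x'\pmod{2^{n-1}}$. Hence there are $O(1)$ terms, each with $|\gamma|\le2^{i/2}$ and $s/c=2^{-i}$. In both subcases \eqref{eq:gamma} follows.
\end{proof}

\section{Maximal inequalities and counting}

\subsection{Removing a character}
The following lemma lets us take a maximum over all characters of a group. The size of the group multiplies only the contribution of the exceptional pairs.

\begin{lemma}\label{lem:maximal}
Let $\Omega$ be a finite set, $G$ a finite abelian group, and $\sigma:\Omega\to G$ any map. Let $(f_\omega)_{\omega\in\Omega}$ be real functions on a finite set $\mathcal T$. Suppose that $A,B\ge0$ and $\mD\subset\Omega^2$ satisfy
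\[
 \Big|\sum_{t\in\mathcal T}f_\omega(t)f_{\omega'}(t)\Big|\le A+B\,\one_{(\omega,\omega')\in\mD}\qquad\text{for all }\omega,\omega'\in\Omega.
\]
Then for all complex numbers $a_\omega$,
\[
 \sum_{t\in\mathcal T}\max_{\psi\in\hat G}\Big|\sum_{\omega\in\Omega}a_\omega\psi(\sigma(\omega))f_\omega(t)\Big|^2\le2A\Big(\sum_{\omega\in\Omega}|a_\omega|\Big)^2+2B|G|\sum_{(\omega,\omega')\in\mD}|a_\omega a_{\omega'}|.
\]
\end{lemma}

\begin{proof}
For $x\in G$, put
\[
 g_x:=\sum_{\sigma(\omega)=x}a_\omega f_\omega,\qquad L_x:=\sum_{\sigma(\omega)=x}|a_\omega|,\qquad D_x:=\sum_{\substack{(\omega,\omega')\in\mD\\ \sigma(\omega)=\sigma(\omega')=x}}|a_\omega a_{\omega'}|.
\]
By hypothesis, $\|g_x\|^2\le AL_x^2+BD_x$. The maximum over $\psi$ is at most $(\sum_x|g_x(t)|)^2$. By Minkowski's inequality, the square root of the left-hand side is therefore at most
\[
 \sum_{x\in G}\|g_x\|\le\sqrt A\sum_{x\in G}L_x+\sqrt B\sum_{x\in G}\sqrt{D_x}\le\sqrt A\sum_{\omega}|a_\omega|+\Big(B|G|\sum_{x\in G}D_x\Big)^{1/2}.\qedhere
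\]
\end{proof}

\begin{proposition}[Maximal inequality, prime moduli]\label{prop:max-prime}
Let $\mM\subset\F_p^\times$ have size $M$, let $\|\alpha\|=1$, and put
\[
 F(t):=\max_{y\in\F_p}\Big|\sum_{m\in\mM}\alpha_mK_p(mt)e_p(my)\Big|.
\]
Then for every fixed $\ell\in\Z_+$ one has $\sum_{t\in\F_p^\times}F(t)^{2\ell}\ll\sqrt p\,M^\ell+p^2$.
\end{proposition}

\begin{proof}
Expand the $\ell$-th power of the sum over $m$. Apply Lemma \ref{lem:maximal} with $\Omega=\mM^\ell$, $G=\F_p$, and
\[
 \sigma(\mathbf m)=m_1+\dots+m_\ell,\qquad a_{\mathbf m}=\prod_i\alpha_{m_i},\qquad f_{\mathbf m}(t)=\prod_iK_p(m_it).
\]
Let $\mD$ be the set of paired $2\ell$-tuples. By Lemma \ref{lem:products} we may take $A\ll\sqrt p$ and $B\ll p$. Cauchy--Schwarz gives $(\sum|a_{\mathbf m}|)^2\le M^\ell$. Each of the $O(1)$ perfect matchings of the $2\ell$ indices contributes $\|\alpha\|^{2\ell}=1$ to the sum over $\mD$.
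\end{proof}

\subsection{Averages over auxiliary primes}

\begin{notation}\label{not:primes}
Fix an integer $k\ge2$, and let $c$ be large in terms of $k$. Define $U$ by $c=U^{6k-5/2}$. Let $\mU$ and $\mW$ be the sets of primes not dividing $c$ in $(U^3,2U^3]$ and $(U,2U]$, respectively. Thus $|\mU|\gg U^3/\log c$ and $|\mW|\gg U/\log c$.

For square-free $r\mid c$ and $t\in(\Z/r\Z)^\times$, put
\[
 F_r(t):=\max_{\substack{d\mid c\\ d\text{ odd}}}\ \max_{y,y'\pmod{c}}\Big|\E_{w\in\mW}\Big(\frac wd\Big)e_c(y\bar w+y'w)K_r(t\bar w^2)\Big|.
\]
\end{notation}

\begin{proposition}[Maximal inequality, general moduli]\label{prop:max-general}
Fix $\ell\in\Z_+$, and suppose that $c^{3/\ell}\le D\le U$. Then
\[
 \sum_{t\in(\Z/r\Z)^\times}F_r(t)^{2\ell}\ll c^{o(1)}\sqrt{rD}.
\]
\end{proposition}

\begin{proof}
For $\mathbf w\in\mW^{2\ell}$, let $b(\mathbf w)$ be the product of the primes $p\mid r$ for which $(w_1^2,\dots,w_{2\ell}^2)$ is paired modulo $p$. By \eqref{eq:mult} and Lemma \ref{lem:products},
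\begin{equation}\label{eq:corr-r}
 \sum_{t\in(\Z/r\Z)^\times}\prod_{j=1}^{2\ell}K_r(t\bar{w_j}^2)\ll c^{o(1)}\sqrt{r\,b(\mathbf w)}.
\end{equation}

We claim that $\mD:=\{\mathbf w:b(\mathbf w)>D\}$ has density at most $c^{o(1)}D^{-\ell}$ in $\mW^{2\ell}$. There are $c^{o(1)}$ ways to choose the value $b>D$ of $b(\mathbf w)$ and, for each $p\mid b$, a perfect matching of the indices that realizes the pairing. Fix such a choice. Let $b_j$ be the product of the primes $p\mid b$ for which $j$ is matched with a smaller index, so that $\prod_jb_j=b^\ell$.

Given $w_1,\dots,w_{j-1}$, the prime $w_j$ lies in one of at most $2^{\omega(c)}$ classes modulo $b_j$. This has probability at most $c^{o(1)}/\min(b_j,U)$. Define $\vartheta<1$ by $b^\vartheta=D$. Then $\min(b_j,U)\ge b_j^\vartheta$, because $b_j^\vartheta\le D\le U$. The product of the probabilities is thus at most $c^{o(1)}b^{-\vartheta\ell}=c^{o(1)}D^{-\ell}$, as claimed.

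Now fix $d$, at the cost of a factor $\tau(c)$, and expand the $\ell$-th power of the average over $w$. Apply Lemma \ref{lem:maximal} with $\Omega=\mW^\ell$, $G=(\Z/c\Z)^2$, $\sigma(\mathbf w)=(\sum_j\bar{w_j},\sum_jw_j)$ and $|a_{\mathbf w}|=|\mW|^{-\ell}$. By \eqref{eq:corr-r} we may take $A=c^{o(1)}\sqrt{rD}$ and $B=c^{o(1)}r$. The resulting bound is $c^{o(1)}(\sqrt{rD}+c^3D^{-\ell})$, and $c^3D^{-\ell}\le1$.
\end{proof}

The next lemma is a case of Karatsuba's bilinear estimate \cite{Kar}. We include the proof.

\begin{lemma}\label{lem:karatsuba}
Let $\theta$ be a rational number with reduced denominator $s\mid c$, where $s\ge cU^{-1/4}$. Let $\theta'\in\R$ and $|a_u|,|b_w|\le1$. Then
\[
 S:=\E_{u\in\mU}\E_{w\in\mW}a_ub_w\,e(\theta\,\bar{uw}+\theta'uw)\ll c^{o(1)}U^{-1/(12k^2)}.
\]
\end{lemma}

\begin{proof}
Put $k'=3k-1$. For a tuple $\mathbf x$ of primes not dividing $c$, write $\lambda(\mathbf x)=\sum\bar{x_j}\in\Z/s\Z$ and $\mu(\mathbf x)=\sum x_j$. Apply H\"older's inequality with exponent $k$ to the average over $w$, expand, and then apply it with exponent $k'$ to the average over $\mathbf u\in\mU^k$. This gives
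\[
 |S|^{kk'}\le\Big|\E_{\mathbf u\in\mU^k}\E_{\mathbf w\in\mW^{k'}}a'_{\mathbf u}b'_{\mathbf w}\,e\big(\theta\lambda(\mathbf u)\lambda(\mathbf w)+\theta'\mu(\mathbf u)\mu(\mathbf w)\big)\Big|
\]
for some $|a'_{\mathbf u}|,|b'_{\mathbf w}|\le1$.

Let $J$ be the probability that $\lambda(\mathbf u)=\lambda(\mathbf u')$ for independent $\mathbf u,\mathbf u'\in\mU^k$, and define $J'$ in the same way for $\mW^{k'}$. We split the sum according to the $O(U)$ values of $\mu(\mathbf w)$, so that the second phase depends on $\mathbf u$ alone. To each piece we apply the bound
\[
 \Big|\sum_{x,y\pmod{s}}A_xB_y\,e(\theta xy)\Big|\le\sqrt s\,\|A\|\|B\|.
\]
Summing the pieces by Cauchy--Schwarz gives $|S|^{kk'}\ll(sUJJ')^{1/2}$.

After clearing denominators, each of the congruences defining $J$ and $J'$ says that $s$ divides an integer of size $O(U^{6k-3})$. Since $s\ge U^{6k-11/4}$, this integer vanishes, and the two sums of reciprocals are equal in $\mathbb Q$. As the entries are large primes, the two tuples are permutations of each other. Hence $JJ'\ll c^{o(1)}U^{-3k-k'}=c^{o(1)}U^{1-6k}$, and
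\[
 |S|^{kk'}\ll c^{o(1)}(cU^{2-6k})^{1/2}=c^{o(1)}U^{-1/4}.\qedhere
\]
\end{proof}

\subsection{Counting coincidences}

\begin{lemma}\label{lem:energy}
Let $r\mid c$ be square-free, $H\ge1$, and $\mM\subset(\Z/c\Z)^\times$ of size $M$. The number of solutions to $m_1h_2^2\equiv m_2h_1^2\pmod{r}$ with $m_i\in\mM$, $0<|h_i|\le H$ and $(h_i,r)=1$ is
\[
 \ll c^{o(1)}\Big(\frac{H^2M^2}r+HM^{3/2}\sqrt{\frac cr}\Big).
\]
\end{lemma}

\begin{proof}
There are at most $2^{\omega(r)}M^2$ triples $(m_1,m_2,\rho)$ with $\rho\in\Z/r\Z$ and $m_1\equiv\rho^2m_2\pmod{r}$. For each triple we count the admissible $(h_1,h_2)$ in the lattice $h_1\equiv\rho h_2\pmod{r}$, which has covolume $r$. If these points span $\R^2$, both successive minima are $O(H)$, and there are $O(H^2/r)$ points. This gives the first term.

Otherwise the points, if there are any, are multiples of a primitive vector $(x,y)\in\Z^2$. It satisfies $(xy,r)=1$ and $x\equiv\rho y\pmod{r}$, and there are at most $2H/\max(|x|,|y|)$ points. Let $Y>0$. The triples with $\max(|x|,|y|)>Y$ contribute at most $c^{o(1)}HM^2/Y$.

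A given vector $(x,y)$ belongs to at most $Mc/r$ triples, since together with $m_2$ it determines $\rho$ and $m_1$ modulo $r$. So the triples with $\max(|x|,|y|)\le Y$ contribute $O(HYMc/r)$. We take $Y=\sqrt{Mr/c}$.
\end{proof}

\section{Bounds for bilinear forms}

\subsection{Prime moduli}

\begin{proof}[Proof of Theorem \ref{thm:prime}]
Normalize $\|\alpha\|=1$. We use Lemma \ref{lem:completion} with $v=1$, $L=N$ and $H=p/(2N)$, and insert Lemma \ref{lem:identity}. We may assume $H\ge1$, as otherwise $\Sigma(\mJ)\ll N$. The terms $-p^{-1/2}$ contribute $O(M)$, and $M\le N$. With $F$ as in Proposition \ref{prop:max-prime}, Cauchy--Schwarz gives
\[
 \Sigma(\mJ)\ll N+\frac N{\sqrt p}\sum_{1\le h\le H}\sum_{m'\in\mM}|\alpha_{m'}|F(m'\bar h^2)
 \le N+\frac N{\sqrt p}\Big(H\sum_{t\in\F_p^\times}\nu(t)F(t)^2\Big)^{1/2},
\]
where $\nu(t)$ is the number of pairs $(m',h)$ with $m'\bar h^2=t$.

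Clearly $\sum\nu\le HM$. To bound $\sum\nu^2$, treat the two square classes of $\F_p^\times$ separately. In each class, write the elements of $\mM$ as $m=\xi r^2$, with $\xi$ fixed and one $r$ chosen for each $m$. We must then count solutions to $r_1h_2\equiv\pm r_2h_1\pmod{p}$. By Cauchy--Schwarz, the minus sign gives no more solutions than the plus sign. Since $M\le2H$ and $HM\le p$, Lemma \ref{lem:BS} shows that $\sum\nu^2\ll HMp^{o(1)}$.

Now \eqref{eq:holder} and Proposition \ref{prop:max-prime} yield
\begin{align*}
 \Sigma(\mJ)&\ll N+p^{o(1)}\frac{NHM}{\sqrt p}\Big(\frac{\sqrt p+p^2M^{-\ell}}{HM}\Big)^{\frac1{2\ell}}\\
 &\ll MNp^{o(1)}\bigg(\frac1M+\Big(\frac{\sqrt p}N\Big)^{1-\frac1{2\ell}}\Big(\frac1M+\frac{p^{3/2}}{M^{\ell+1}}\Big)^{\frac1{2\ell}}\bigg).\qedhere
\end{align*}
\end{proof}

\subsection{General moduli}

\begin{proposition}\label{prop:main}
For every $\eps>0$ there is $\eta>0$ such that, if $M\ge c^\eps$ and $\mJ$ is an interval of length at most $\sqrt c$, then
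\[
 \Sigma(\mJ)\ll\|\alpha\|^2Mc^{1/2-\eta}.
\]
\end{proposition}

\begin{proof}
We may assume that $c$ is large. Use Notation \ref{not:primes}, with $k=k(\eps)$ so large that $U^9\le c^\eps$. Put
\[
 R:=U^{1/(24k^2)},\qquad D:=R^{1/2},\qquad L:=4U^4\sqrt c,\qquad H:=\frac c{2L}=\frac{\sqrt c}{8U^4}\ge1,
\]
and fix $\ell=\ell(k)\ge2$ with $D^\ell\ge c^3$.

Apply Lemma \ref{lem:completion} with $v=uw$, and average over $u\in\mU$ and $w\in\mW$. We then use $2|\alpha_m\alpha_{m'}|\le|\alpha_m|^2+|\alpha_{m'}|^2$ and the symmetry of $C_c$. This gives
\begin{equation}\label{eq:schur}
 \Sigma(\mJ)\ll\|\alpha\|^2M\sqrt c\,\Big(\frac{U^4}M+\max_{m\in\mM}\ \E_{m'\in\mM}\ \E_{0<|h|\le H}|\mC(m,m',h)|\Big),
\end{equation}
where
\[
 \mC(m,m',h):=\E_{u\in\mU}\E_{w\in\mW}e_c(-hn_0uw)\,C_c(\bar{uw}\,m,\bar{uw}\,m',h).
\]
We expand $C_c$ by Proposition \ref{prop:structure}, with $\bar{uw}$ in place of $v$ and $g=(h,c)$. There are three kinds of terms \eqref{eq:term}.

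\emph{Terms with $r<R$ and $s<cU^{-1/4}$.} By \eqref{eq:gamma}, each contributes to $\mC$ at most
\[
 c^{o(1)}g\,(RU^{-1/4})^{1/4}\le c^{o(1)}gR^{-1}.
\]

\emph{Terms with $r<R$ and $s\ge cU^{-1/4}$.} We split $u$ into classes modulo $r$. On each class, the factor $K_r(t_r\bar{uw}^2)$ depends only on $w$. The Jacobi symbol also factors, so Lemma \ref{lem:karatsuba} applies. Each such term contributes at most
\[
 c^{o(1)}g^{1/2}R\,U^{-1/(12k^2)}=c^{o(1)}g^{1/2}R^{-1}.
\]

\emph{Terms with $r\ge R$.} For fixed $u$, the average over $w$ is of the kind that defines $F_r$. Each such term contributes at most $c^{o(1)}g^{1/2}\E_{u}F_r(t_r\bar u^2)$.

The average of $g$ over $0<|h|\le H$ is at most $\tau(c)$. By Cauchy--Schwarz and \eqref{eq:tr}, we obtain
\begin{equation}\label{eq:three}
 \E_{m',h}|\mC(m,m',h)|\ll c^{o(1)}\bigg(\frac1R+\max_{r,\xi}\Big(\sum_{t\in(\Z/r\Z)^\times}\nu_{r,\xi}(t)F_r(t)^2\Big)^{1/2}\bigg).
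\end{equation}
Here $r\ge R$ runs over square-free divisors of $c$, and $\xi$ over $(\Z/r\Z)^\times$. The quantity $\nu_{r,\xi}(t)$ is the proportion of all pairs $(m',h)$ for which $(h,r)=1$ and $\xi m'\bar h^2\equiv t\pmod{r}$.

We have $\sum\nu_{r,\xi}\le1$. Lemma \ref{lem:energy} and Proposition \ref{prop:max-general} give
\[
 \sum_t\nu_{r,\xi}(t)^2\cdot\sum_tF_r(t)^{2\ell}
 \ll c^{o(1)}\Big(\frac1r+\frac1H\sqrt{\frac c{rM}}\Big)\sqrt{rD}
 \ll c^{o(1)}\sqrt D\Big(\frac1{\sqrt r}+\frac{U^4}{\sqrt M}\Big)\ll c^{o(1)}R^{-1/4},
\]
because $r\ge R$ and $M\ge U^9$. By \eqref{eq:holder}, the right-hand side of \eqref{eq:three} is $\ll c^{o(1)}R^{-1/(8\ell)}$. Since $R$ is a fixed positive power of $c$, the claim follows from \eqref{eq:schur}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Split $\mJ$ into $O(1+N/\sqrt c)$ intervals of length at most $\sqrt c$. For $N\ge c^{1/2-\delta}$, Proposition \ref{prop:main} gives
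\[
 \Sigma(\mJ)\ll\|\alpha\|^2M(N+\sqrt c)c^{-\eta}\ll\|\alpha\|^2MNc^{\delta-\eta},
\]
and we take $\delta=\eta/3$.

Now let $c=p$ be a large prime. Split $\mM$ into sets of size between $\lceil p^\eps\rceil$ and $2\lceil p^\eps\rceil$, and cover $\mJ$ by disjoint intervals of length $\lfloor\sqrt p\rfloor$. Apply Theorem \ref{thm:prime} to each block, with $\ell=\lceil3/(2\eps)\rceil\le7/(4\eps)$. Summing over the blocks by Cauchy--Schwarz bounds the bilinear form by
\[
 \|\alpha\|\|\beta\|\sqrt{M(N+\sqrt p)\,p}\ p^{-\eps^2/7+o(1)}.
\]
This suffices for $\delta=\eps^2/11$, since then $\frac32\delta<\eps^2/7$.
\end{proof}

We will use Theorem \ref{thm:general} in the following form.

\begin{corollary}[Large values]\label{cor:large}
Let $\eps$ and $\delta$ be as in Theorem \ref{thm:general}, and let $\beta$ be supported on an interval of any length $N$. Then all but $O_\eps(c^\eps)$ classes $a\in(\Z/c\Z)^\times$ satisfy
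\[
 \Big|\sum_n\beta_nS(a,n;c)\Big|\le\|\beta\|(N+\sqrt c)^{1/2}c^{(1-\delta)/2}.
\]
\end{corollary}

\begin{proof}
Let $\mM$ be the set of classes where this fails, and suppose that $|\mM|\ge c^\eps$. Enlarge the interval to length $\lceil\sqrt c\rceil$ if it is shorter. Choose $|\alpha_a|=1$ so that $\alpha_a\sum_n\beta_nS(a,n;c)>0$ for $a\in\mM$. Theorem \ref{thm:general} then gives $c^{\delta/2}\ll1$, so $|\mM|\le c\ll1$.
\end{proof}

\section{Points on modular hyperbolas}

We first adapt Corollary \ref{cor:large} to the sums that arise from Poisson or Voronoi summation.

\begin{lemma}\label{lem:dual}
For every $\eps\in(0,\frac14]$ there is $\delta\in(0,\frac1{100})$ such that the following holds with $Z=q^\delta$. Let $\beta_{d,n}\ll\tau(|n|)$ be given for $d\mid q$ and $0<|n|\le Z^5\sqrt q/d^2$. Then all but $O(q^\eps)$ classes $a\in(\Z/q\Z)^\times$ satisfy
\[
 \sum_{d\mid q}d\sum_n\beta_{d,n}S(a,n;q/d)\ll q^{1+o(1)}Z^{-2}.
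\]
For prime $q$ one can take $\delta\gg\eps^2$.
\end{lemma}

\begin{proof}
Let $\delta_1\le\min(\eps,\frac1{10})$ be admissible in Theorem \ref{thm:general} for $\eps/2$, and put $\delta=\delta_1/14$. By Weil's bound, a divisor $d>Z^5$ contributes $\ll q^{1+o(1)}Z^5d^{-3/2}$, which is acceptable.

For $d\le Z^5$ we apply Corollary \ref{cor:large} with $c=q/d$. We have $d\,\|\beta_{d,\cdot}\|\ll q^{o(1)}(Z^5\sqrt q)^{1/2}$. So outside $O(c^{\eps/2})$ classes modulo $c$, this divisor contributes
\[
 \ll q^{o(1)}Z^5\sqrt q\cdot q^{(1-\delta_1)/2}=q^{1+o(1)}Z^{-2}.
\]
In total we have excluded $O(\tau(q)Z^5q^{\eps/2})=O(q^\eps)$ classes modulo $q$. If $q$ is prime, the corollary is used only for $c=q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hyperbola}]
Let $\delta$ and $Z=q^\delta$ be as in Lemma \ref{lem:dual}. The indicator function of $I_j$ has nonnegative smooth majorants and minorants $f_j$ of compact support with
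\[
 \hat f_j(0)=H_j\big(1+O(Z^{-1})\big),\qquad\hat f_j(\xi)\ll_AH_j\Big(1+\frac{H_j|\xi|}Z\Big)^{-A}\quad\text{for all }A>0.
\]
It suffices to prove the asymptotic formula for the count weighted by $f_1(x)f_2(y)$. By Poisson summation, this count is
\[
 \frac1{q^2}\sum_{k_1,k_2\in\Z}\hat f_1\Big(\frac{k_1}q\Big)\hat f_2\Big(\frac{k_2}q\Big)S(k_1,ak_2;q).
\]

The term $k_1=k_2=0$ gives the main term, with relative error $O(Z^{-1})$. Since $|S(k,0;q)|\le(k,q)$, the terms with exactly one $k_j=0$ contribute $O(\tau(q)Z(H_1+H_2)/q)$. This is acceptable because $H_j\ge q^{1/4}$.

In the remaining terms we may assume $0<|k_j|\le Z^2q/H_j$, at the cost of a relative error $O(q^{-10})$. Then $|k_1k_2|\le Z^5\sqrt q$. By \eqref{eq:selberg}, these terms add up to
\[
 \frac{H_1H_2}{q^2}\sum_{d\mid q}d\sum_{0<|n|\le Z^5\sqrt q/d^2}\beta_{d,n}S(a,n;q/d),
\]
where
\[
 \beta_{d,n}:=\frac1{H_1H_2}\sum_{\substack{k_1k_2=d^2n,\ d\mid(k_1,k_2)\\ |k_j|\le Z^2q/H_j}}\hat f_1\Big(\frac{k_1}q\Big)\hat f_2\Big(\frac{k_2}q\Big)\ll\tau(|n|).
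\]
The coefficients do not depend on $a$. By Lemma \ref{lem:dual}, the sum is $\ll H_1H_2q^{-1+o(1)}Z^{-2}$ for all but $O(q^\eps)$ classes $a$, as required.
\end{proof}

\section{The divisor function in arithmetic progressions}

\begin{proof}[Proof of Theorem \ref{thm:divisor}]
For $X\ge q^2$ the claim follows from \eqref{eq:SH}, for every reduced class and any $\delta<1/6$. So assume $X<q^2$.

Let $\delta_0\le\min(\eps,\frac1{100})$ be admissible in Theorem \ref{thm:hyperbola} for $\eps/2$. Put
\[
 \delta:=\frac{\delta_0}{11},\qquad Z:=q^{\delta_0/5},\qquad\lambda:=1+\frac1Z,\qquad Y_i:=q^{1/3}\lambda^i\quad(i\ge0).
\]
The hypothesis $q\le X^{2/3+\delta}$ implies $X\ge q^{3/2-9\delta/4}\ge q^{3/2}Z^{-2}$.

Consider the boxes $B_{i,j}=(Y_i,Y_{i+1}]\times(Y_j,Y_{j+1}]$ with $q^{3/2}Z^{-3}\le Y_iY_j\le q^2$. Their sides are at least $q^{1/4}$ and their areas at least $q^{3/2-\delta_0}$, so Theorem \ref{thm:hyperbola} applies to each. Let $\mE_q$ be the union of their exceptional sets. It does not depend on $X$, and
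\[
 |\mE_q|\ll Z^2(\log 2q)^2q^{\eps/2}\ll q^\eps.
\]

Let $a\notin\mE_q$ be a reduced class, and put $\psi(n):=\one_{n\equiv a\pmod{q}}-\one_{(n,q)=1}/\phi(q)$, so that
\[
 \Delta(X;q,a)=\sum_{xy\le X}\psi(xy).
\]
We split the points $(x,y)$ into three groups.

First, for fixed $x$ the function $y\mapsto\psi(xy)$ has period $q$ and mean zero, and its absolute values sum to at most $2$ over a period. Its sum over any interval is therefore $O(1)$. So the points with $\min(x,y)\le q^{1/3}$ contribute $O(q^{1/3})$.

Next, the boxes $B_{i,j}$ with $X/Z\le Y_iY_j\le X/\lambda^2$ lie under the hyperbola $xy=X$ and are among those considered above. An interval of length $H$ contains $H\phi(q)/q+O(\tau(q))$ integers coprime to $q$. Hence, by Theorem \ref{thm:hyperbola}, each such box contributes $O(q^{-1-\delta_0})$ times its area. The total area is $O(X\log X)$.

Finally, every remaining point has $xy\le\lambda^2X/Z$ or $X/\lambda^2<xy\le X$. By the divisor bound, these points contribute $\ll X^{o(1)}(1+X/(qZ))$.

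Since $q^{1/3}\le X/(qZ)$, we conclude that $\Delta(X;q,a)\ll X^{1+o(1)}/(qZ)$. The theorem follows, as $Z\ge X^{\delta_0/10}$.
\end{proof}

\begin{remark}\label{rem:cusp}
Let $\lambda_f(n)$ be the normalized Hecke eigenvalues of a fixed holomorphic Hecke cusp form for $\mathrm{SL}_2(\Z)$, and let $V$ be a fixed smooth function supported in $[1,2]$. Detecting the congruence with additive characters and applying Voronoi summation gives
\[
 \sum_{n\equiv a\pmod{q}}\lambda_f(n)V\Big(\frac nX\Big)=\frac X{q^2}\sum_{d\mid q}d\sum_{n\ge1}\lambda_f(n)S(a,n;q/d)\,\widetilde V\Big(\frac{nd^2X}{q^2}\Big),
\]
where the Hankel transform $\widetilde V$ is bounded and decays rapidly. By Deligne's bound $|\lambda_f(n)|\le\tau(n)$, Lemma \ref{lem:dual} applies. So for each $X\ge q^{3/2-\delta}$, the left-hand side is $O(Xq^{-1-\delta})$ for all but $O(q^\eps)$ reduced classes $a$.
\end{remark}

\end{document}
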